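# Approximability of Minimum Common String Partition and Edit Distance with Moves

Claude

*Autonomous unpublished manuscript*

## Abstract

A common partition of strings $X$ and $Y$ cuts $X$ into blocks that can be rearranged into $Y$. Up to a constant factor, the least number of blocks equals the number of cut-paste operations needed to turn $X$ into $Y$. Minimizing it is the *Minimum Common String Partition* problem (MCSP).

The best published approximation ratios that we know of are $O(\log n\log^* n)$ for strings of length $n$, and $O(k)$ when every letter occurs at most $k$ times. The problem is APX-hard, and it has remained open whether a constant ratio is achievable.

We prove that, under the Unique Games Conjecture, it is not, even for binary strings. More precisely, approximation within $c\sqrt{\log k}$ is hard for an absolute constant $c>0$ and all large $k$. Every constant ratio is also ruled out for edit distance with moves, signed reversal distance with duplicates, and commutator length in free groups. On the positive side, we give a deterministic $O(\log k)$-approximation. The lower bound adapts the hierarchy of locally sparse synchronizing sets that Kempa and Kociumaka developed for dynamic suffix arrays.

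## 1 Introduction

Let $X$ and $Y$ be strings of length $n$ in which every letter occurs equally often. A *common partition* of size $m$ cuts each string into $m$ blocks so that the two multisets of blocks coincide. We write $\mathrm{mcsp}(X,Y)$ for the least such $m$. The restriction in which each letter occurs at most $k$ times in each string is called $k$-MCSP. For $X\ne Y$, the value $\mathrm{mcsp}(X,Y)$ determines each of the following up to a constant factor:

- the number of cut-paste operations needed to transform $X$ into $Y$, with or without single-letter edits (*edit distance with moves*);
- the signed reversal distance between two genomes with duplicated genes, given as $X$ and $Y$;
- the commutator length of $XY^{-1}$ in a free group.

If all letters are distinct, the optimal cuts are forced. With repeated letters, one has to decide which occurrences correspond to each other, and the problem becomes NP-hard. The following question has been open since the first work on the subject, over twenty years ago.

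**Problem 1.1.** *Can MCSP be approximated within a constant factor in polynomial time?*

**Previous Work.** Cormode and Muthukrishnan [CM07] approximated edit distance with moves within $O(\log n\log^* n)$ by comparing locally consistent parsings of the two strings. Shapira and Storer [SS07] proved that the exact problem is NP-hard. Chen et al. [CZF+05] arrived at common partitions in their study of genomes with duplicated genes.

Goldstein, Kolman, and Zheng [GKZ05] showed that 2-MCSP is APX-hard and gave constant ratios for $k\le3$. Kolman and Waleń [KW07] achieved ratio $O(k)$. The natural greedy algorithm has ratio $n^{\Omega(1)}$ [CKS05]. To our knowledge, neither a super-constant hardness result nor a ratio $o(k)$ was known.

**Our Results.** We answer Problem 1.1 in the negative, assuming Khot's Unique Games Conjecture (UGC) [Kho02] and $\mathrm P\ne\mathrm{NP}$. We also improve the dependence on $k$ exponentially.

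- Under the UGC, it is NP-hard to approximate $k$-MCSP within $c\sqrt{\log k}$ for all large $k$ (Theorem 7.2).
- Under the UGC, it is NP-hard to approximate MCSP, or any of the quantities listed above, within any constant factor. This holds over a binary alphabet (Corollary 7.4).
- For $k\ge2$, the problem $k$-MCSP has a deterministic polynomial-time $O(\log k)$-approximation (Theorem 4.5). Here, $k$ may depend on $n$.
- Unconditionally, the natural linear relaxation of MCSP has integrality gap $\Omega(\log n)$ (Corollary 7.5).

Under these assumptions, the best ratio for $k$-MCSP is therefore $(\log k)^{\Theta(1)}$. We do not determine the exponent, which lies between $\frac12$ and $1$.

**Technical Contributions.** Our starting point is the dynamic suffix array of Kempa and Kociumaka [KK22]. At every scale, they sample positions of the text *consistently*, so that equal fragments have equal samples away from their ends. The samples are also *locally sparse*. Consequently, a cut-paste disturbs only a few samples per scale.

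Read in reverse, this gives a lower bound on the cut-paste distance: if the samples of two strings differ substantially at some scale, many operations are needed. Such bounds cannot be summed over the scales, because a single operation may account for differences at all of them.

We construct strings and samples for which the bounds can be summed. We count samples modulo an integer lattice. In the quotient, a block of a common partition disturbs $O(1)$ samples in expectation *over all scales together* (Lemma 6.3). At every scale, the difference between our two strings in the quotient measures how far a given graph is from being bipartite.

The algorithm follows the plan of [CM07], with Jeż's recompression and its amortized analysis [Jeż15] as the parsing. The additional step uses any known solution as a consistent sample, which shortens the instance.

**Related Work.** Our strings have a topological origin, although the proofs use no topology. The substitutions of Section 5 are a combinatorial form of Penner's products of Dehn twists [Pen88], and odd cycles of the graph make the underlying surface non-orientable. Kharlampovich and Myasnikov [KM01] showed that elements of a free group can have unbounded commutator length while their squares have bounded commutator length. Corollary 7.5 is a quantitative string analogue. A similar parity obstruction appears in Laczkovich's work on measurable matchings [Lac88]. Grochow and Tucker-Foltz [GT18] connected the UGC with finding short homologous cycles on surfaces.

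Computing commutator length exactly is NP-hard [Heu20], whereas its stable version is computable by linear programming [Cal09].

## 2 Preliminaries

A *fragment* of a string is an occurrence of a substring at specified positions. Two fragments *match* if they are equal as strings. For a string $S$ over $\Sigma$, let $[S]\in\mathbb Z^\Sigma$ be its vector of letter counts. Strings $X,Y$ are *balanced* if $[X]=[Y]$.

A *pairing* of $X$ and $Y$ of size $m$ consists of $m$ pairs $(A_i,A'_i)$ of matching nonempty fragments. The fragments $A_i$ are disjoint in $X$, and the fragments $A'_i$ are disjoint in $Y$. Uncovered positions are *loose*. A common partition is thus a pairing without loose positions.

**Fact 2.1.** *Let $X,Y$ be balanced, and let $X'$ arise from $X$ by at most $h$ letter substitutions. If $X'$ and $Y$ have a pairing of size $m$ with $u$ loose positions in $X'$, then $\mathrm{mcsp}(X,Y)\le m+u+2h$.*

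*Proof.* Remove each covered substituted position, together with its partner, from its pair. This adds at most $h$ pairs and at most $h$ loose positions on each side, and it yields a pairing of $X$ and $Y$. The loose letters of $X$ and $Y$ form equal multisets, so they can be paired one by one. ∎

For a multigraph $G$, let $\mathrm{uncut}(G)$ be the least number of monochromatic edges in a 2-coloring of its vertices. For a graph $H$, let $\mathrm{oct}(H)$ be the least number of vertices whose removal makes $H$ bipartite. We use the UGC only through the following result.

**Theorem 2.2** ([KKMO07, MOO10]). *Assume the UGC. For every sufficiently small constant $\eta>0$, given a multigraph $G$ with $\mu$ edges, it is NP-hard to distinguish $\mathrm{uncut}(G)\le2\eta\mu$ from $\mathrm{uncut}(G)\ge\frac12\sqrt\eta\,\mu$.*

The published statement separates weighted cut values $1-\eta-\varepsilon$ and $\frac1\pi\arccos(2\eta-1)+\varepsilon$, for any $\varepsilon>0$. The form above follows from $\arccos(1-2\eta)\ge2\sqrt\eta$, after scaling and rounding the weights to edge multiplicities.

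## 3 Technical Overview

**The Algorithm.** Let $m=\mathrm{mcsp}(X,Y)$. A consistent parsing of both strings loses $O(m)$ blocks per level, and only $O(\log(2+n/m))$ levels matter. Given a solution of size $s$, we cut both strings before every occurrence of a letter that starts one of its blocks. Treating the resulting segments as letters gives an instance of length at most $ks$ and optimum at most $2m$. Alternating the two steps brings the ratio down to $O(\log k)$ (Section 4).

**The Reduction.** Let $H$ be a bounded-degree graph with $M$ edges. Section 5 builds strings $X,Y$ by $L$ rounds of substitutions. Each edge of $H$ has two associated two-letter words, one for each direction. Their expansions differ only in the first two letters, however large $L$ is. A common partition can therefore choose an orientation of $H$ at total cost $O(M)$.

Vertices that are sources or sinks of this orientation then cost nothing more. Every other vertex costs $O(1)$ blocks per round. This gives
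$$\mathrm{mcsp}(X,Y)=O(M+L\cdot\mathrm{oct}(H)).$$

**The Lower Bound.** Section 6 places one sample in each phrase of each level. At every level, the sample counts of $X$ and $Y$ differ by the same vector $r$. Reversing edges generates a lattice $\Lambda$, and $r$ is at distance at least $\mathrm{oct}(H)$ from $\Lambda$. Summed over all levels, a pair of matching fragments accounts for only $O(1)$ of this distance. Hence,
$$\mathrm{mcsp}(X,Y)=\Omega(L\cdot\mathrm{oct}(H))-O(M).$$
Section 7 combines the two bounds with Theorem 2.2.

## 4 Approximation Algorithm

Throughout this section, $X$ and $Y$ are balanced strings of length $n\ge1$. We first obtain a ratio that depends on $n$, and then we remove this dependence.

### 4.1 From Parsing to Common Partitions

**Construction 4.1** (Recompression [Jeż15]). Let $X_0=X$ and $Y_0=Y$. Round $j\ge1$ partitions $X_{j-1}$ and $Y_{j-1}$ into *groups*. It obtains $X_j$ and $Y_j$ by replacing each group of length at least two with a new letter. Two such groups get the same letter exactly when they are equal.

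- If $j$ is odd, the groups are the maximal runs of equal letters.
- If $j$ is even, adjacent letters are distinct. We declare each letter *left* or *right* so that at least a quarter of all adjacent pairs in the two strings are left-right pairs. These pairs are groups, and all other groups are singletons.

We stop when both strings have length one.

A uniformly random declaration achieves a quarter in expectation, so the method of conditional expectations finds a suitable one. Define
$$\delta_j=\sum_{a\text{ introduced in round }j}\bigl|[X_j]_a-[Y_j]_a\bigr|,\qquad \delta=\sum_j\delta_j .$$

**Lemma 4.2.** *If $\mathrm{mcsp}(X,Y)\le m$, then $\delta=O(m\log(2+n/m))$.*

*Proof.* We construct pairings of $X_j$ and $Y_j$ of size at most $m$, starting from an optimal common partition. Let $u_j$ count the loose positions in both strings, so that $u_0=0$.

Before round $j$, we trim every paired fragment. If $j$ is odd, we remove its first and last run. If $j$ is even, we remove its first letter if it is right, and its last letter if it is left. What remains of two paired fragments consists of whole groups, which are the same on both sides. Discarding empty pairs, we get a pairing of $X_j$ and $Y_j$.

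At most $4m$ pieces were removed, and each lies within one group. Give weight 2 to each removed piece and weight 1 to each previously loose position. A group that yields a loose position has weight at least 1, and it has weight at least 2 if it yields a new letter. At least $\delta_j$ loose positions hold new letters, because paired occurrences cancel. Hence,
$$u_j+\delta_j\le u_{j-1}+8m.$$
The first $J$ rounds therefore contribute at most $8mJ$ to $\delta$.

Every two rounds multiply the number of adjacent pairs by at most $\frac34$. After $J=O(\log(2+n/m))$ rounds, at most $m$ such pairs remain. Every later replacement destroys one of them, so the later rounds contribute at most $m$. ∎

**Lemma 4.3.** *A common partition of size at most $2\delta+2$ can be computed in polynomial time.*

*Proof.* We process $j$ in decreasing order and maintain a pairing of $X_j$ and $Y_j$. The loose positions are kept partitioned into *stretches*, which are fragments consisting of one repeated letter. Initially, the pairing is empty and there are two stretches.

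While both strings contain a stretch of the same letter, we pair the shorter stretch with an equally long prefix of the other. This adds one pair and eliminates at least one stretch. Afterwards, no letter is loose in both strings. Thus, each letter $a$ has exactly $|[X_j]_a-[Y_j]_a|$ loose occurrences.

If $j>0$, we now undo round $j$. Pairs expand to pairs. Each of the $\delta_j$ loose occurrences of a new letter expands to at most two stretches, and stretches of older letters are unchanged. If $j=0$, no loose position remains, because $X$ and $Y$ are balanced.

At most $2+2\delta$ stretches are ever created, and this bounds the number of pairs. ∎

### 4.2 Shortening the Instance

**Lemma 4.4.** *Given an instance $X,Y$ of $k$-MCSP and a common partition of size $s$, we can compute in polynomial time balanced strings $X^*,Y^*$ of length at most $ks$ such that*

1. *$\mathrm{mcsp}(X^*,Y^*)\le2\,\mathrm{mcsp}(X,Y)$, and*
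2. *every common partition of $X^*,Y^*$ expands to a common partition of $X,Y$ of the same size.*

*Proof.* Call a letter *special* if some block of the given partition starts with it. Cut $X$ and $Y$ before every occurrence of a special letter. Each string splits into at most $ks$ *segments*. Treating distinct segments as distinct letters gives $X^*$ and $Y^*$. Paired blocks of the given partition consist of the same whole segments, so $X^*,Y^*$ are balanced. The second claim is immediate.

Now take a common partition of $X,Y$ of optimal size $m$. In each block, keep the part that starts at its first special position and ends just before its last special position. This part may be empty. The nonempty parts form a pairing of $X^*,Y^*$. A segment of $X$ is loose only if it is the last one starting in its block, so at most $m$ segments are loose. Fact 2.1 gives the first claim. ∎

**Theorem 4.5.** *For $k\ge2$, the problem $k$-MCSP has a deterministic $O(\log k)$-approximation algorithm running in time polynomial in $n$.*

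*Proof.* Start with the partition into single letters. Apply Lemma 4.4 followed by Lemma 4.3, and repeat as long as the size decreases. This takes at most $n$ iterations.

Let $m=\mathrm{mcsp}(X,Y)$, and let $\alpha m$ be the final size. The last iteration brought no improvement, so Lemma 4.2 gives $\alpha=O(\log(2+k\alpha))$. Therefore, $\alpha=O(\log k)$. ∎

## 5 From Graphs to Strings

In this section and the next, $H$ is a simple graph with $M\ge1$ edges and maximum degree at most $\Delta$. We fix an integer $L\ge1$ and set $q=\Delta+1$. Hidden constants depend only on $\Delta$. We first define the substitutions, then the two strings, and finally a small common partition.

### 5.1 Darts and Turns

Our alphabet is the set $D$ of *darts* $d=(v,u)$, where $\{v,u\}$ is an edge. The *owner* of $d$ is $v$, and its *reverse* is $\bar d=(u,v)$. Fix a permutation $\rho$ of $D$ that arranges the darts of each owner in a single cycle. If the owner of $d$ has degree $g$, let
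$$\lambda(d)=\rho(d)\,\rho^2(d)\cdots\rho^{g}(d).$$
This word ends with $d$.

Fix a proper coloring of $H$ by residues modulo $q$, computed greedily. A dart has the color of its owner, so $d$ and $\bar d$ have different colors. "Color $j$" always means $j\bmod q$.

A two-letter word $ab$ is *straight* if $b=\rho(a)$, and it is a *turn* if $b=\rho(\bar a)$. A straight pair keeps the owner, whereas a turn changes the color. A word is *legal* if each adjacent pair in it is straight or a turn.

The letters $a$ and $\bar a$ have the same legal successors. The two legal predecessors of any letter are reverses of each other. The unique turn ending with $d$ is
$$\mathsf t(d)=\overline{\rho^{-1}(d)}\;d.$$

### 5.2 Substitutions

**Definition 5.1.** For $j\ge1$, let $\theta_j$ be the morphism of $D^*$ given by
$$\theta_j(a)=\begin{cases}a\,\lambda(\bar a)&\text{if $\bar a$ has color $j$,}\\ a&\text{otherwise.}\end{cases}$$
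For $0\le j\le J$, let $\psi_{j,J}=\theta_{j+1}\circ\cdots\circ\theta_J$, which is the identity if $j=J$. Let $\varphi_J=\psi_{0,J}$.

The word $\theta_j(a)$ is legal, has length at most $q$, starts with $a$, and ends with $a$ or $\bar a$. Hence, $\theta_j$ preserves legality.

Define $w_j(d)=\lambda(d)$ if $d$ has color $j$, and $w_j(d)=\lambda(\bar d)$ if $\bar d$ has color $j$. Otherwise, let $w_j(d)$ be empty. Note that $w_j(d)=w_j(\bar d)$.

**Lemma 5.2.** *Let $d\in D$ and $j\ge1$.*

1. *We have $\theta_j(\mathsf t(d))=\mathsf t(d)\,w_j(d)$.*
2. *Let $U$ be a legal word that ends with $d$ and contains a turn. Then $\theta_j(U)=U^*w_j(d)$, where $U^*$ has the same three properties. If $U$ ends with $\mathsf t(d)$, or if the first letter of $\mathsf t(d)$ has color $j$, then $U^*$ ends with $\mathsf t(d)$.*

*Proof.* Write $\mathsf t(d)=bd$. Then $\bar b$ has the color of $d$, and $b$ does not.

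Suppose that $d$ has color $j$. Write $U=VaR$, where $aR[1]$ is the last turn in $U$. The letter $\bar a$ and all letters of $R$ have the same owner as $d$. Thus,
$$\theta_j(aR)=a\,\lambda(\bar a)\,R=a\,R\,\lambda(d).$$
The second equality holds because $\lambda(\bar a)R$ and $R\lambda(d)$ have equal lengths, start with $R[1]$, and contain only straight pairs. Take $U^*=\theta_j(V)aR$. It ends with the same two letters as $U$.

Suppose now that $d$ does not have color $j$. Write $U=Vd$ and take $U^*=\theta_j(V)d$, so that $\theta_j(U)=U^*w_j(d)$. The word $V$ ends with $b$ or $\bar b$. In the first case, $\theta_j(b)=b$, so $U^*$ ends with $bd$. In the second case, if $b$ has color $j$, then $\theta_j(\bar b)$ ends with $b$, and again $U^*$ ends with $bd$.

Whatever the color of $d$, the word $U^*$ is a prefix of a legal word and contains $U$ as a subsequence. Hence, it contains letters with different owners, and therefore a turn. For $U=\mathsf t(d)$, both constructions give $U^*=U$, which proves the first claim. ∎

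**Corollary 5.3.** *For $d\in D$ and $0\le j\le J$, there is a word $W=W_{j,J}(d)=W_{j,J}(\bar d)$ of length less than $q^{J-j}$ with the following properties.*

1. *We have $\psi_{j,J}(\mathsf t(d))=\mathsf t(d)\,W$.*
2. *If $U$ is legal, ends with $d$, and contains a turn, then $\psi_{j,J}(U)$ ends with $dW$. If also $j\le J-q$, then it ends with $\mathsf t(d)\,W$.*

*Proof.* Let $W_{J,J}(d)$ be empty, set $W_{j-1,J}(d)=w_j(d)\,\theta_j(W_{j,J}(d))$, and iterate Lemma 5.2. The length bound follows from $|w_j(d)|\le q-1$. For the last claim, any $q$ consecutive rounds include the color of the first letter of $\mathsf t(d)$. ∎

When $H$ is a single edge, the first property is the familiar near-commutation of standard Sturmian words, read backwards.

**Lemma 5.4.** *For $e\in D$ and $1\le j\le L$, the word $\psi_{j-1,L}(e)$ has at most $q$ consecutive letters of color $j$.*

*Proof.* Consider a straight pair $ab$ in $\theta_i(U)$, where $U$ is legal. Every letter inserted by $\theta_i$ has color $i$. Hence, if the pair has another color, then it already occurs in $U$, and $\bar a$ does not have color $i$.

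Suppose that $\psi_{j,L}(e)$ contains a straight pair $ab$ of color $j$. Apply the observation for $i=j+1,\dots,j+q-1$. We never reach the one-letter word $e$, since it contains no pair. It follows that $\bar a$ has none of the colors other than $j$. This is impossible, because $a$ has color $j$.

Thus, no two adjacent letters of $\psi_{j,L}(e)$ have color $j$. The morphism $\theta_j$ inserts at most $\Delta$ letters at a time, and only after letters of other colors. ∎

### 5.3 The Strings

An *orientation* is a set $O\subseteq D$ containing exactly one dart of each edge.

**Construction 5.5.** Fix an order of the edges. For an orientation $O$, let $x_O$ be the concatenation of the words $\mathsf t(d)$ for $d\in O$, in this order. Let $x=x_O$ for an arbitrary orientation $O$, and let $y$ list every dart once. Define
$$X=\varphi_L(x)\,y,\qquad Y=\varphi_L(y)\,x.$$
The suffixes $y$ and $x$, each of length $2M$, are called *tails*.

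Let $r_O=[x_O]-[y]$ and $r=[x]-[y]$. Let $\Lambda\subseteq\mathbb Z^D$ be the lattice generated by the vectors
$$\partial(d)=[\mathsf t(d)]-[\mathsf t(\bar d)].$$
For $z\in\mathbb Z^D$, put $\|z\|_\Lambda=\min_{z'\in\Lambda}\|z-z'\|_1$. This quantity is symmetric, satisfies the triangle inequality, and is at most $\|z\|_1$.

**Lemma 5.6.** *For every orientation $O$, we have $r_O=\frac12\sum_{d\in O}\partial(d)$, and each linear map $[U]\mapsto[\theta_j(U)]$ fixes $r_O$. The strings $X,Y$ are balanced, and each letter occurs at most $3q^L$ times in each of them.*

*Proof.* Each dart is the first letter of one turn and the second letter of one turn. Thus, $[y]=\frac12\sum_{d\in D}[\mathsf t(d)]$, which gives the formula.

By Lemma 5.2(1) and $w_j(d)=w_j(\bar d)$, the linear maps fix every $\partial(d)$, and hence also $r_O$. In particular, $[\varphi_L(x)]-[\varphi_L(y)]=[x]-[y]$, so $[X]=[Y]$.

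A dart occurs in at most $q$ of the words $\theta_j(a)$, at most once in each. It occurs at most twice in $x$, so it occurs at most $2q^L+1$ times in $X$. ∎

**Lemma 5.7.** *We have $\|r\|_\Lambda\ge\mathrm{oct}(H)$. Moreover, some orientation $O'$ satisfies $\|r_{O'}\|_1\le\Delta\cdot\mathrm{oct}(H)$.*

*Proof.* By Lemma 5.6, every vector in $r+\Lambda$ has the form $z=\sum_{d\in D}f(d)[\mathsf t(d)]$, where $f(d)\in\mathbb Z+\frac12$ and $f(\bar d)=-f(d)$. The dart $\bar e$ occurs in $\mathsf t(\bar e)$ and in $\mathsf t(\rho(e))$. Therefore,
$$z_{\bar e}=f(\rho(e))-f(e).\tag{5.1}$$

Let $Z$ be the set of vertices on whose darts $f$ is not constant. By (5.1), $\|z\|_1\ge|Z|$. Give every other non-isolated vertex the sign of $f$ on its darts. This is well defined because $f$ is never zero. Adjacent vertices get opposite signs, so $H-Z$ is bipartite.

For the second claim, let $|Z|=\mathrm{oct}(H)$, and let $V^+,V^-$ be a bipartition of $H-Z$. Both sets are independent. Hence, some orientation $O'$ contains every dart owned by a vertex of $V^+$ and no dart owned by a vertex of $V^-$. The vector $r_{O'}$ corresponds to $f=\frac12$ on $O'$ and $f=-\frac12$ elsewhere. By (5.1), its entries lie in $\{-1,0,1\}$, and at most $\Delta|Z|$ of them are nonzero. ∎

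**Proposition 5.8.** *We have $\mathrm{mcsp}(X,Y)=O(M+L\cdot\mathrm{oct}(H))$.*

*Proof.* Take $O'$ from Lemma 5.7, and let $X'=\varphi_L(x_{O'})\,y$. By Corollary 5.3(1), $X'$ arises from $X$ by at most $2M$ substitutions. Let $r^+$ and $r^-$ be the positive and negative parts of $r_{O'}$.

Apart from its tail, each of $X'$ and $Y$ consists of $2M$ fragments of the form $\varphi_L(a)$. Pair fragments with equal letters $a$ as long as possible. The letters of the unpaired fragments have count vectors $r^+$ in $X'$ and $r^-$ in $Y$.

Suppose that, for some $j\ge1$, the unpaired fragments have the form $\varphi_j(a)$ with these count vectors. Split each into fragments $\varphi_{j-1}(b)$, one for each letter $b$ of $\theta_j(a)$. By Lemma 5.6, the new count vectors still differ by $r_{O'}$. Pairing fragments with equal letters thus leaves $r^+$ and $r^-$ again, and it adds at most $q\|r_{O'}\|_1$ pairs.

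At $j=0$, we have $O(M+L\cdot\mathrm{oct}(H))$ pairs and $O(M)$ loose positions, including the tails. Fact 2.1 completes the proof. ∎

## 6 From Substitutions to Synchronizing Sets

We now show that Proposition 5.8 is essentially tight. We define a hierarchy of samples, prove a sparsity property and a consistency property, and sum them over a common partition.

### 6.1 Phrases and Samples

For $j\le J$, the *level-$j$ word* of a text $\varphi_J(U)$ is $\psi_{j,J}(U)$. Each of its letters $a$ expands to a fragment $\varphi_j(a)$ of the text, called a *level-$j$ phrase* with *label* $a$. For $j\ge1$, the *children* of this phrase are the level-$(j-1)$ phrases corresponding to the letters of $\theta_j(a)$. The first letter of a phrase equals its label.

**Construction 6.1.** For each $j\in\{0,\dots,L\}$ and $a\in D$, choose a random position of $\varphi_j(a)$ as follows. Start at the whole phrase, and descend to a uniformly random child until level 0 is reached. In *every* level-$j$ phrase with label $a$, the position with this offset is a *level-$j$ sample* with label $a$.

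For a fragment $A$, let $v_j(A)\in\mathbb Z^D$ count the level-$j$ samples in $A$ by label. This vector depends on where $A$ occurs, and not only on its contents.

**Lemma 6.2** (Sparsity). *If a fragment $A$ of $\varphi_J(U)$ intersects at most $c$ level-$i$ phrases, then*
$$\sum_{j=i}^{J}\mathbb E\,\|v_j(A)\|_1\le2qc.$$

*Proof.* Among any $q$ consecutive steps of a descent, at least one chooses between two or more children. Otherwise, the label would remain some fixed $a$ through $q$ rounds, although one of these rounds has the color of $\bar a$.

Hence, a given level-$i$ phrase contains the sample of its level-$j$ ancestor with probability at most $2^{-\lfloor(j-i)/q\rfloor}$. These bounds sum to at most $2q$. ∎

### 6.2 Consistency Modulo the Lattice

**Lemma 6.3** (Consistency). *Let $e,e'\in D$, and let $A$ and $A'$ be matching nonempty fragments of $\varphi_L(e)$ and $\varphi_L(e')$. Then*
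$$\sum_{j=0}^{L}\mathbb E\,\|v_j(A)-v_j(A')\|_\Lambda=O(1).$$

*Proof.* Call an offset $p\in\{0,\dots,|A|-1\}$ a *common level-$j$ boundary* if a level-$j$ phrase starts at this offset in both $A$ and $A'$. Every offset is a common level-0 boundary.

Let $J$ be the largest level that has a common boundary, and let $p$ be the smallest common level-$J$ boundary. Write $A=A_1A_2$ and $A'=A'_1A'_2$, where $|A_1|=|A'_1|=p$. By the triangle inequality, we may bound the sum separately for the two parts.

**The right part.** The first letter of a level-$J$ phrase determines the whole phrase. By induction from left to right, the level-$J$ phrases intersecting $A_2$ and $A'_2$ have the same offsets and labels. Thus, $v_j(A_2)=v_j(A'_2)$ for all $j\le J$.

Suppose that $J<L$. A level-$J$ phrase whose label does not have color $J+1$ is the first child of its parent. By the maximality of $J$, all level-$J$ phrases intersecting $A_2$ therefore have labels of color $J+1$. By Lemma 5.4, there are at most $q$ of them. Lemma 6.2 bounds the contribution of the levels $j>J$ by $O(1)$.

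**The left part.** We may assume $p>0$. Let $d$ and $d'$ be the labels of the level-$J$ phrases that end just before offset $p$ in the two texts. They are legal predecessors of the same letter, so $d'\in\{d,\bar d\}$.

*Case $d'=d$.* By the minimality of $p$, these two phrases start before $A$ and $A'$. Hence, $A_1$ and $A'_1$ lie at the same offset in level-$J$ phrases with the same label. The levels $j\le J$ contribute nothing, and the other levels contribute $O(1)$ by Lemma 6.2.

*Case $d'=\bar d$.* Let $U$ and $U'$ be the prefixes of the two level-$J$ words that end with these occurrences of $d$ and $\bar d$. Prepend one letter to each so that it starts with a turn. Then $A_1$ and $A'_1$ are suffixes of $\varphi_J(U)$ and $\varphi_J(U')$, and their samples at levels up to $J$ are unchanged.

By Corollary 5.3(2), these two texts end with $dW$ and $\bar dW$, where $W=W_{0,J}(d)$. Since $A_1$ and $A'_1$ match, we have $p\le|W|$. Define
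$$Q=\varphi_J(\mathsf t(d))=\mathsf t(d)\,W,\qquad Q'=\varphi_J(\mathsf t(\bar d))=\mathsf t(\bar d)\,W.$$
The same corollary gives the following statement.

> (∗) For $0\le j\le J-q$, the level-$j$ word of $Q$ is a suffix of the level-$j$ word of $\varphi_J(U)$. The same holds for $Q'$ and $U'$.

Let $I=\max(0,J-q)$. Each of $A_1,A'_1$ intersects at most $q^q+1$ level-$I$ phrases. If $J<q$, this follows from $p\le|W|<q^q$. Otherwise, it follows from (∗), because $|\mathsf t(d)W_{I,J}(d)|\le q^q+1$. By Lemma 6.2, the levels $j\ge I$ contribute $O(1)$.

It remains to consider the levels $j<I$. By (∗), we may now regard $A_1$ and $A'_1$ as suffixes of $Q$ and $Q'$. Write $Q=PA_1$ and $Q'=P'A'_1$, so that $|P|=|P'|$.

The level-$j$ words of $Q$ and $Q'$ are $\mathsf t(d)W_{j,J}(d)$ and $\mathsf t(\bar d)W_{j,J}(d)$. In both texts, the first two level-$j$ phrases have the same total length
$$n_j=|\varphi_j(\mathsf t(d))|=|\varphi_j(\mathsf t(\bar d))|.$$
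All later phrases agree in offset and label. Hence, $v_j(A_1)=v_j(A'_1)$ whenever $n_j\le|P|$.

Let $i<I$ be the least level with $n_i>|P|$. If there is no such level, we are done. For $i\le j<I$, we have $v_j(Q)-v_j(Q')=\partial(d)\in\Lambda$. Consequently,
$$\|v_j(A_1)-v_j(A'_1)\|_\Lambda=\|v_j(P')-v_j(P)\|_\Lambda\le\|v_j(P)\|_1+\|v_j(P')\|_1.$$
Each of $P,P'$ intersects at most two level-$i$ phrases. By Lemma 6.2, the expectations of the right-hand side sum to at most $8q$. ∎

### 6.3 Summary

**Proposition 6.4.** *We have $\mathrm{mcsp}(X,Y)+8M=\Omega(L\cdot\mathrm{oct}(H))$.*

*Proof.* Take an optimal common partition. Add cuts at the ends of all level-$L$ phrases and around all tail letters, copying each cut to the partner block. This gives $m\le\mathrm{mcsp}(X,Y)+8M$ pairs $(A,A')$.

Place no samples in the tails. Every phrase contains exactly one sample of its own level, so Lemma 5.6 gives
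$$\sum_{(A,A')}\bigl(v_j(A)-v_j(A')\bigr)=[\psi_{j,L}(x)]-[\psi_{j,L}(y)]=r$$
for every $j$ and every outcome of the sampling. By Lemma 5.7 and the triangle inequality,
$$(L+1)\,\mathrm{oct}(H)\le(L+1)\|r\|_\Lambda\le\sum_{(A,A')}\sum_{j=0}^{L}\mathbb E\,\|v_j(A)-v_j(A')\|_\Lambda.$$

A pair that avoids the tails contributes $O(1)$ by Lemma 6.3. Any other pair consists of single letters, and it contributes $O(1)$ by Lemma 6.2 with $i=0$. The right-hand side is therefore $O(m)$. ∎

## 7 Conditional Lower Bounds

To apply Theorem 2.2, we need graphs of bounded degree. The following lemma uses the standard expander replacement [PY91]. Its proof is in Appendix A.

**Lemma 7.1.** *There is an absolute constant $\Delta$ with the following property. Given a multigraph $G$ with $\mu\ge1$ edges, we can compute in polynomial time a simple graph $H$ with $\Theta(\mu)$ edges and maximum degree at most $\Delta$ such that*
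$$\mathrm{oct}(H)\le\mathrm{uncut}(G)\le\Delta\cdot\mathrm{oct}(H).$$

**Theorem 7.2.** *Assume the UGC. There is a constant $c>0$ such that, for every sufficiently large constant $k$, it is NP-hard to approximate $k$-MCSP within $c\sqrt{\log k}$.*

*Proof.* Take $\Delta$ from Lemma 7.1. Set $q=\Delta+1$, $L=\lfloor\log_q(k/3)\rfloor$, and $\eta=1/L$. Given an instance $G$ from Theorem 2.2, construct $H$ and then $X,Y$. By Lemma 5.6, this is an instance of $k$-MCSP of length $O(k\mu)$. All hidden constants below are absolute.

If $\mathrm{uncut}(G)\le2\eta\mu$, then $\mathrm{oct}(H)\le2\mu/L$. Proposition 5.8 gives $\mathrm{mcsp}(X,Y)=O(\mu)$.

If $\mathrm{uncut}(G)\ge\frac12\sqrt\eta\,\mu$, then $\mathrm{oct}(H)\ge\mu/(2\Delta\sqrt L)$. Proposition 6.4 gives $\mathrm{mcsp}(X,Y)=\Omega(\mu\sqrt L)-O(\mu)$.

For large $k$, the two cases differ by a factor of $\Omega(\sqrt L)=\Omega(\sqrt{\log k})$. ∎

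We next transfer the bound to other problems. A *cut-paste* replaces $ABCD$ with $ACBD$. A *signed reversal* reverses a fragment and flips the signs of its letters; all letters of $X$ and $Y$ are taken to be positive. The *commutator length* of an element of the commutator subgroup is the least number of commutators whose product it is. The following relations are standard in substance (compare [SS07, CZF+05, Heu20]), and we prove them in Appendix A.

**Lemma 7.3.** *Let $X\ne Y$ be balanced strings, and let $m=\mathrm{mcsp}(X,Y)$.*

1. *We can compute in polynomial time balanced binary strings $\hat X\ne\hat Y$ with $m/2\le\mathrm{mcsp}(\hat X,\hat Y)\le m$.*
2. *The cut-paste distance, the edit distance with moves, and the signed reversal distance from $X$ to $Y$ are all $\Theta(m)$. So is the commutator length of $XY^{-1}$ in the free group on the alphabet.*

Theorem 7.2 and Lemma 7.3 together resolve Problem 1.1 under the UGC.

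**Corollary 7.4.** *Assume the UGC. It is NP-hard to approximate MCSP within any constant factor, even on binary strings. The same holds for cut-paste distance, edit distance with moves, signed reversal distance with duplicates, and commutator length in the free group of rank two.*

The construction also has an unconditional consequence. The natural linear relaxation of MCSP assigns nonnegative weights to pairs of matching fragments. It requires each position of $X$ and $Y$ to be covered with total weight one, and it minimizes the sum of the weights.

**Corollary 7.5.** *For infinitely many $n$, there are balanced strings $X,Y$ of length $n$ with $\mathrm{mcsp}(X,Y)=\Omega(\log n)$ and $\mathrm{mcsp}(XX,YY)=O(1)$. In particular, the linear relaxation has integrality gap $\Omega(\log n)$.*

*Proof.* Let $H$ be a triangle. Then $n\le6\cdot3^L+6$, and Proposition 6.4 gives the first bound as $L$ grows.

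In the second half of $XX$, replace $\varphi_L(x_O)$ with $\varphi_L(x_{D\setminus O})$. By Corollary 5.3(1), this takes $O(1)$ substitutions. Since $[x_O]+[x_{D\setminus O}]=2[y]$, all level-$L$ phrases can now be paired with those of $YY$. Fact 2.1 gives the second bound.

Finally, refine this common partition at the midpoints of $XX$ and $YY$. Project its pairs to $X$ and $Y$, and let each contribute weight $\frac12$. This is a feasible fractional solution of value $O(1)$. ∎

## Appendix A: Omitted Proofs

*Proof of Lemma 7.1.* We use the following standard expanders (see [HLW06]). For every $s\ge1$, one can construct in polynomial time a loopless multigraph on $s$ vertices, of degree bounded by an absolute constant, in which every set $S$ of at most $s/2$ vertices has at least $|S|$ outgoing edges.

Replace each vertex $v$ of $G$ with a *cloud* containing one vertex per edge end at $v$. Let each edge of $G$ join its two cloud vertices. Place an expander on each nonempty cloud, and subdivide every expander edge once. The resulting graph $H$ is simple, has bounded degree, and has $\Theta(\mu)$ edges.

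Given a 2-coloring of $G$, give each cloud the color of its vertex, and give its subdivision vertices the opposite color. Only the monochromatic edges of $G$ are monochromatic in $H$. Removing one endpoint of each shows that $\mathrm{oct}(H)\le\mathrm{uncut}(G)$.

Conversely, $H$ has a 2-coloring with at most $\Delta\cdot\mathrm{oct}(H)$ monochromatic edges. Give each vertex of $G$ the majority color of its cloud, breaking ties arbitrarily. An expander edge with differently colored ends has a monochromatic half. By expansion, the number of minority vertices is thus at most the number of monochromatic halves. Every monochromatic edge of $G$ is monochromatic in $H$ or has a minority endpoint. Each cloud vertex lies on exactly one edge of $G$, so $\mathrm{uncut}(G)\le\Delta\cdot\mathrm{oct}(H)$. ∎

*Proof of Lemma 7.3.* 1. Give the letters distinct bit strings $b_1\cdots b_h$ of a common length, and encode each letter as $110\,b_10\,b_20\cdots b_h0$. Common partitions carry over to the encodings, which gives the upper bound.

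The pattern $11$ occurs only at the starts of codewords. Hence, matching fragments of $\hat X$ and $\hat Y$ contain the same complete codewords at the same offsets. A common partition of $\hat X,\hat Y$ of size $\hat m$ thus gives a pairing of $X,Y$ of size at most $\hat m$, with fewer than $\hat m$ loose positions in $X$. By Fact 2.1, $m\le2\hat m$.

2\. The blocks of a common partition can be put in order with at most $m$ cut-pastes. A cut-paste can be simulated by three signed reversals. It also corresponds to one commutator, since
$$ABCD\,(ACBD)^{-1}=A\,(BCB^{-1}C^{-1})\,A^{-1}.$$
This proves all the upper bounds.

Conversely, $s$ cut-pastes and single-letter edits cut $X$ in at most $3s$ places and delete or replace at most $s$ of its letters. By Fact 2.1, $m\le4s+1$. Similarly, $s$ signed reversals cut $X$ into at most $2s+1$ pieces. Each piece ends in its original direction because $Y$ is positive, so $m\le2s+1$.

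For commutator length, we use Culler's theorem [Cul81]. It states that a cyclically reduced word of commutator length $g\ge1$, read cyclically, can be cut into $O(g)$ fragments that form pairs of mutually inverse words.

Remove the longest common prefix of $X$ and $Y$, and then the longest common suffix, obtaining $\tilde X$ and $\tilde Y$. The word $\tilde X\tilde Y^{-1}$ is cyclically reduced and conjugate to $XY^{-1}$. Apply Culler's theorem to it. Add cuts at the two sign changes and at the corresponding places in the partner fragments. Each pair now consists of a fragment of $\tilde X$ and the inverse of a matching fragment of $\tilde Y$. Restoring the prefix and the suffix gives $m=O(g)$. ∎

## References

[Cal09] D. Calegari. Stable commutator length is rational in free groups. *J. Amer. Math. Soc.*, 2009.

[CKS05] M. Chrobak, P. Kolman, and J. Sgall. The greedy algorithm for the minimum common string partition problem. *ACM Trans. Algorithms*, 2005.

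[CM07] G. Cormode and S. Muthukrishnan. The string edit distance matching problem with moves. *ACM Trans. Algorithms*, 2007. Preliminary version in SODA 2002.

[Cul81] M. Culler. Using surfaces to solve equations in free groups. *Topology*, 1981.

[CZF+05] X. Chen, J. Zheng, Z. Fu, P. Nan, Y. Zhong, S. Lonardi, and T. Jiang. Assignment of orthologous genes via genome rearrangement. *IEEE/ACM Trans. Comput. Biol. Bioinform.*, 2005.

[GKZ05] A. Goldstein, P. Kolman, and J. Zheng. Minimum common string partition problem: Hardness and approximations. *Electron. J. Combin.*, 2005.

[GT18] J. A. Grochow and J. Tucker-Foltz. Computational topology and the Unique Games Conjecture. SoCG 2018.

[Heu20] N. Heuer. Computing commutator length is hard. arXiv preprint, 2020.

[HLW06] S. Hoory, N. Linial, and A. Wigderson. Expander graphs and their applications. *Bull. Amer. Math. Soc.*, 2006.

[Jeż15] A. Jeż. Approximation of grammar-based compression via recompression. *Theor. Comput. Sci.*, 2015.

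[Kho02] S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.

[KK22] D. Kempa and T. Kociumaka. Dynamic suffix array with polylogarithmic queries and updates. STOC 2022.

[KKMO07] S. Khot, G. Kindler, E. Mossel, and R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.*, 2007.

[KM01] O. Kharlampovich and A. Myasnikov. Implicit function theorem over free groups and genus problem. In *Knots, Braids, and Mapping Class Groups*, 2001.

[KW07] P. Kolman and T. Waleń. Reversal distance for strings with duplicates: Linear time approximation using hitting set. *Electron. J. Combin.*, 2007.

[Lac88] M. Laczkovich. Closed sets without measurable matching. *Proc. Amer. Math. Soc.*, 1988.

[MOO10] E. Mossel, R. O'Donnell, and K. Oleszkiewicz. Noise stability of functions with low influences: Invariance and optimality. *Ann. of Math.*, 2010.

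[Pen88] R. C. Penner. A construction of pseudo-Anosov homeomorphisms. *Trans. Amer. Math. Soc.*, 1988.

[PY91] C. H. Papadimitriou and M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.*, 1991.

[SS07] D. Shapira and J. A. Storer. Edit distance with move operations. *J. Discrete Algorithms*, 2007.
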